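\documentclass[reqno,a4paper]{amsart}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{algorithmic,algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}

\title[Dimension-free global convergence of the modified MSA]{The modified MSA with controlled diffusion: global convergence at a dimension-free rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The modified method of successive approximations (MSA) treats a stochastic control problem by alternating a forward equation, a linear backward equation and a pointwise minimisation.
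We prove that it converges geometrically to the global optimum for uniformly elliptic problems in which the drift and the covariance are affine in the control and the control cost is strongly convex.
No convexity in the state is assumed and the horizon is arbitrary.
The rate does not depend on the dimension of the state or of the control, provided the data are bounded in Hilbert--Schmidt norm. This bound need not be small.
The proof rests on dimension-free versions of the Krylov--Safonov and Evans--Krylov theorems, which we establish.
They follow from a Feldman--H\'ajek type theorem for It\^o processes with adapted covariance.
\end{abstract}

\maketitle

\section{Introduction}
Few stochastic control problems can be solved explicitly, and when the state has many components the Bellman equation cannot be solved on a grid either.
One then turns to iterative methods which work along trajectories.
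Such a method should find the global optimum, it should allow control of the diffusion coefficient, and the number of iterations should not grow with the dimension.
We show that the modified MSA of Kerimkulov, \v{S}i\v{s}ka and Szpruch~\cite{kss} has all three properties on a class of nonconvex problems.

Let $W$ be a $d$-dimensional Wiener process with its augmented filtration, and let $T\in(0,\infty)$.
The set $\mathcal A$ of admissible controls consists of the progressively measurable processes with values in $A\subset\R^k$.
For $\alpha\in\mathcal A$ the state $X=X^\alpha$ solves
\begin{equation}\label{sde}
dX_t=b(t,X_t,\alpha_t)\,dt+\sigma(t,X_t,\alpha_t)\,dW_t\,,\qquad X_0=x_0\in\R^d\,.
\end{equation}
The cost and its infimum are
\begin{equation}\label{cost}
J(\alpha)=\E\Big[\int_0^Tf(t,X_t,\alpha_t)\,dt+g(X_T)\Big]\,,\qquad J^*=\inf_{\alpha\in\mathcal A}J(\alpha)\,.
\end{equation}
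With the Hamiltonian $\cH(t,x,y,z,a)=b(t,x,a)\cdot y+\tr(\sigma^\top(t,x,a)z)+f(t,x,a)$, the adjoint equation is
\begin{equation}\label{adjoint}
dY_t=-D_x\cH(t,X_t,Y_t,Z_t,\alpha_t)\,dt+Z_t\,dW_t\,,\qquad Y_T=Dg(X_T)\,.
\end{equation}
Omitting the arguments $(t,x,y,z)$, the augmented Hamiltonian of~\cite{kss} is
\begin{equation}\label{augmented}
\tilde\cH(a',a)=\cH(a)+\frac\rho2\Big(|b(a)-b(a')|^2+|\sigma(a)-\sigma(a')|^2+|D_x\cH(a)-D_x\cH(a')|^2\Big)\,.
\end{equation}
We study their algorithm without changing it.

\begin{algorithm}[h!]
\caption{Modified MSA}\label{alg}
\begin{algorithmic}
\STATE{Choose any $\alpha^0\in\mathcal A$.}
\FOR{$n=1,2,\dots$}
\STATE{Solve~\eqref{sde} and then~\eqref{adjoint} with the control $\alpha^{n-1}$. Call the solution $(X^n,Y^n,Z^n)$.}
\STATE{Select measurably $\alpha^n_t\in\arg\min_{a\in A}\tilde\cH(t,X^n_t,Y^n_t,Z^n_t,\alpha^{n-1}_t,a)$.}
\ENDFOR
\end{algorithmic}
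\end{algorithm}

For large $\rho$ each step decreases $J$. However, $J$ is not convex, so descent alone does not lead to the optimum.
We will compare $(Y,Z)$ with $(DV,D^2V\sigma)$, where $V$ is the value function.
This shows that each step removes a fixed proportion of $J-J^*$, and the proportion is determined by bounds on $D^2V$ and $D^3V$.

These bounds are the main difficulty.
When the diffusion is controlled, $V$ solves a fully nonlinear equation.
Its regularity comes from the theorems of Krylov--Safonov and Evans--Krylov, whose classical proofs give constants and exponents that degenerate as $d\to\infty$.
We show that the dimension disappears from both theorems if $\sigma\sigma^\top-I$ is bounded in Hilbert--Schmidt norm.
This is the condition which, by the Feldman--H\'ajek theorem, governs the equivalence of Gaussian measures in infinite dimension.

The paper therefore has three main results.
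Theorem~\ref{thm occupation} compares the occupation measure of an It\^o process with that of a Wiener process, uniformly in $d$.
Theorem~\ref{thm regularity} gives the dimension-free regularity estimates.
Theorem~\ref{thm main} gives the global convergence of Algorithm~\ref{alg}.
As in~\cite{kss}, we count iterations in which~\eqref{sde} and~\eqref{adjoint} are solved exactly. We do not estimate the cost of solving them numerically.

Section~\ref{sec related} discusses earlier work, Section~\ref{sec main} contains the assumptions and statements, and Section~\ref{sec proofs} the proofs.
Two standard tools are recorded in Appendix~\ref{sec appendix}.

\subsection{Related work}\label{sec related}
For the deterministic MSA see~\cite{chernousko}, and for the augmented Hamiltonian see~\cite{lcte}.
In~\cite{kss} it is shown, when $D_x^2\sigma=0$, that the cost decreases along Algorithm~\ref{alg} and that the decrement of the Hamiltonian tends to zero.
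A rate $C/n$ is given there for dynamics linear in the state and convex costs.
Ji and Xu treat recursive costs~\cite{jixu1} and nonconvex control sets~\cite{jixu2}, reaching the global minimum under convexity conditions; see also~\cite{jiliu} for a variant with soft updates.
Sethi and \v{S}i\v{s}ka~\cite{sethi} relate the method to a gradient flow. They prove that the gradient tends to zero in general and that convergence is exponential for strongly convex problems.
Mirror descent for convex problems with measure-valued controls is analysed in~\cite{kssz}.

There are also methods which iterate on feedback controls and allow control of the diffusion.
Zhou and Lu~\cite{zhoulu} prove global convergence of a policy gradient flow under regularity assumptions on the controls along the flow.
Miao~\cite{miao} proves convergence of Howard's iteration on bounded domains, with an arbitrary uniformly elliptic coefficient allowed in dimension one.
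Yu, Du and Tang~\cite{ydt} obtain rates for a proximal method in any dimension when the effect of the control on the diffusion is small.

The classical regularity theory is due to Krylov and Safonov~\cite{ks}, Evans~\cite{evans} and Krylov~\cite{krylov}.
For coefficients sufficiently close to the identity there is the older perturbative theory of Cordes~\cite{cordes}.
We are not aware of dimension-free estimates of this type that need neither such closeness nor continuity of the coefficients.
Eldan, Mikulincer and Zhai~\cite{emz} bound the relative entropy of a martingale at a fixed time by a weighted Hilbert--Schmidt integral. Their weight is not integrable, so a bound on $\sigma\sigma^\top-I$ does not make that integral finite.

Several of our tools are borrowed.
We estimate the Jacobian of a contact map, following Alexandrov, Krylov and Tso~\cite{tso}, and we use paraboloids as in Cabr\'e~\cite{cabre} and Savin~\cite{savin}.
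The resulting bound in measure on second derivatives is of the type found by Lin~\cite{lin}; see also~\cite{mooney}.
The Gaussian form of the Jacobian is that of Ramer~\cite{ramer}.
As in~\cite{evans,krylov}, concavity of the Bellman operator makes second derivatives subsolutions.
The comparison of $Y$ with $DV$ comes from the four step scheme~\cite{mpy,delarue}, and BMO estimates for the adjoint equation are used in~\cite{jixu1,kssz}.
What we add is a way to avoid the covering lemmas and barriers, which depend on the dimension.
They are replaced by a pigeonhole argument over the opening of the paraboloids and by the exchangeability of Wiener increments.

\section{Main results}\label{sec main}
For a vector, a matrix or a higher order array, $|\cdot|$ is the square root of the sum of the squares of all entries. For matrices this is the Hilbert--Schmidt norm.
The operator norm is $\|\cdot\|$, the symmetric $d\times d$ matrices are $\mathbb S^d$, and $P:Q=\tr(P^\top Q)$.
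The symbols $D$ and $\Delta$ refer to the space variable, and $\E_t$ is the conditional expectation at time $t$.
We fix $K\ge1$ and put
\[
\cK=\big\{(b,\Sigma)\in\R^d\times\mathbb S^d:\ |b|\le K,\ \ \Sigma\ge K^{-1}I,\ \ |\Sigma-I|\le K\big\}\,.
\]

\begin{assumption}\label{ass data}
The set $A\subset\R^k$ is nonempty, compact and convex, and $|a|\le K$ on $A$.
We have $\sigma=\Sigma^{1/2}$, where $(b,\Sigma)(t,x,a)\in\cK$.
The running cost is $f=f_1(t,x,a)+f_2(a)$, where $f_2$ is convex and continuous and $|f_2|\le K$.
There are linear maps $c(t,x):\R^k\to\R\times\R^d\times\mathbb S^d$ such that
\[
\big(f_1,\ b,\ \tfrac12(\Sigma-I)\big)(t,x,a)=c(t,x)a\,,\qquad a\in A\,.
\]
The functions $c$ and $g$ belong to $C_b^\infty$ and satisfy
\begin{equation}\label{data bounds}
\|c\|+|Dc|+|D^2c|+|\partial_tc+\tfrac12\Delta c|\le K\,,\qquad |Dg|+|D^2g|+|D^3g|\le K\,.
\end{equation}
\end{assumption}

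\begin{assumption}\label{ass convex}
For some $\tau\in(0,1]$ the function $f_2(a)-\frac\tau2|a|^2$ is convex on $A$.
\end{assumption}

Derivatives of $c$ and $g$ not listed in~\eqref{data bounds} do not enter any constant.
Affine dependence on $a$ is included, by appending to the control a coordinate equal to $1$.
Problems with finitely many actions take this form after relaxation. There $A$ is a simplex, and an entropy penalty satisfies Assumption~\ref{ass convex}.

For an example which uses all the coordinates, let $A$ consist of the pairs $a=(u,E)\in\R^d\times\mathbb S^d$ with $E\ge0$ and $|a|\le L$, and take
\[
b=u\,,\quad \Sigma=I+E\,,\quad f=\tfrac12|a|^2\,,\quad g(x)=\cos\Big(d^{-1/2}\sum_{i<d}\cos(x_i-x_{i+1})\Big)\,.
\]
The controller can multiply the variance by $1+L$ in any direction, and $K$ depends only on $L$.

We begin with the descent estimate of~\cite{kss}, now with a constant independent of the dimension and without the condition $D^2_x\sigma=0$.

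\begin{lemma}\label{lem descent}
Let Assumption~\ref{ass data} hold. There is $\rho_0=\rho_0(K,T)\ge1$ such that for $\rho\ge\rho_0$ and $\alpha,\alpha'\in\mathcal A$,
\[
J(\alpha')-J(\alpha)\le\E\int_0^T\big[\tilde\cH(t,X_t,Y_t,Z_t,\alpha_t,\alpha'_t)-\cH(t,X_t,Y_t,Z_t,\alpha_t)\big]\,dt\,,
\]
where $(X,Y,Z)$ solves~\eqref{sde} and~\eqref{adjoint} with the control $\alpha$.
\end{lemma}

The next theorem is the source of all our regularity estimates.

\begin{theorem}[Occupation measures]\label{thm occupation}
For every $\varepsilon>0$ there is $\delta>0$, depending only on $\varepsilon$ and $K$, with the following property.
Let $d\ge1$ and $r\in(0,1]$. On any filtered probability space let
\[
X_t=\int_0^tb_s\,ds+\int_0^t\Sigma_s^{1/2}\,dW_s\,,\qquad 0\le t\le 2r\,,
\]
where $(b,\Sigma)$ is progressively measurable with values in $\cK$.
Let $U$ be uniform on $[r,2r]$ and independent of $(X,W)$. Let $\mu$ and $\gamma$ be the laws of $(U,X_U)$ and $(U,W_U)$.
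Then for every Borel set $B\subset[r,2r]\times\R^d$,
\[
\gamma(B)\le\delta\ \Longrightarrow\ \mu(B)\le\varepsilon\,,\qquad\text{and}\qquad \mu(B)\le\delta\ \Longrightarrow\ \gamma(B)\le\varepsilon\,.
\]
\end{theorem}

The first implication plays the part of Krylov's estimate, and the second that of the Krylov--Safonov growth lemma.
The random time is needed, since the law at a fixed time can be singular even for $d=1$, see~\cite{fk}.

The Hilbert--Schmidt bound is also needed.
Take $d$ even, $b=0$, and $\Sigma$ diagonal with entries $1+(-1)^i\eta$, where $0<\eta\le\frac12$.
The statistic $t^{-1}\sum_i(-1)^ix_i^2$ has mean $\eta d$ under $\mu$, mean $0$ under $\gamma$, and variance $O(d)$ under both.
Hence the conclusion fails whenever $|\Sigma-I|=\eta\sqrt d\to\infty$, even if $\|\Sigma-I\|\to0$.

Let $V(t,x)$ be the value of the problem started from $x$ at time $t$.

\begin{theorem}[Dimension-free Krylov--Safonov and Evans--Krylov estimates]\label{thm regularity}
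There are $\theta\in(0,1)$ and $C$, depending only on $K$ and $T$, such that the following hold.
\begin{enumerate}[(i)]
\item Let $(\bar b,\bar\Sigma):[0,T]\times\R^d\to\cK$ be of class $C_b^\infty$, and let $\cL=\partial_t+\bar b\cdot D+\frac12\bar\Sigma:D^2$. Then every $u\in C_b^{1,2}([0,T]\times\R^d)$ satisfies
\[
|u(0,x)-u(0,x')|\le C\big(\sup|u|+\sup|\cL u|\big)|x-x'|^\theta\,.
\]
\item Under Assumption~\ref{ass data}, $V$ is twice differentiable in $x$, and
\[
|DV|+|D^2V|\le C\,,\qquad |D^2V(t,x)-D^2V(t,x')|\le C|x-x'|^\theta\,.
\]
If Assumption~\ref{ass convex} also holds, then $D^2V$ is Lipschitz in $x$ with a constant depending only on $K$, $T$ and $\tau$.
\end{enumerate}
\end{theorem}

We can now state the convergence result.

\begin{theorem}[Global convergence]\label{thm main}
Let Assumptions~\ref{ass data} and~\ref{ass convex} hold and let $\rho\ge\rho_0$.
Then problem~\eqref{cost} has a unique optimal control $\alpha^*$.
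There is $C=C(K,T,\tau)$, independent of $d$, $k$ and $x_0$, such that for every $\alpha^0\in\mathcal A$ the iterates of Algorithm~\ref{alg} satisfy
\[
J(\alpha^n)-J^*+\E\int_0^T|\alpha^n_t-\alpha^*_t|^2\,dt\le C\Big(1-\frac1{C\rho}\Big)^n\,,\qquad n\ge0\,.
\]
Moreover, a control $\alpha$ is optimal if and only if $\alpha_t$ minimises $\tilde\cH(t,X_t,Y_t,Z_t,\alpha_t,\cdot)$ for almost every $(t,\omega)$.
\end{theorem}

The last assertion says that the extended Pontryagin principle of~\cite{kss} is sufficient as well as necessary in this class.
Without strong convexity one still reaches any accuracy in a number of steps independent of the dimension.

\begin{corollary}\label{cor}
Let Assumption~\ref{ass data} hold, let $\varepsilon>0$ and put $\tau=\min\{1,\varepsilon/(K^2T)\}$.
There are $\rho$ and $n$, depending only on $K$, $T$ and $\varepsilon$, such that $n$ steps of Algorithm~\ref{alg}, run with the cost $f+\frac\tau2|a|^2$ from any initial control, give $J(\alpha^n)\le J^*+\varepsilon$ for the original problem.
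\end{corollary}

The constants produced by the proofs grow very quickly with $K$. We have not tried to optimise them.

\section{Proofs}\label{sec proofs}
Unless stated otherwise, $C$ depends only on $K$ and $T$ and may change from line to line.

We first collect some bounds on the coefficients.
If $\sigma=\Sigma^{1/2}$ with $\Sigma\ge K^{-1}I$, then $|\sigma P+P\sigma|\ge2K^{-1/2}|P|$ for every matrix $P$, as one sees in an eigenbasis of $\sigma$.
Differentiate $\sigma^2=\Sigma$ once and twice, and use $|PQ|\le|P||Q|$.
This shows that the first two Fr\'echet derivatives of $\Sigma\mapsto\Sigma^{1/2}$ are bounded by $C$ for the norm $|\cdot|$.
Under Assumption~\ref{ass data} we therefore have
\begin{equation}\label{coef}
\begin{gathered}
\|\sigma\|+|D_xb|+|D_x\sigma|+|D_xf|\le C\,,\qquad \|D_x^2\cH\|\le C(1+|y|+|z|)\,,\\
b,\ \sigma,\ D_xb,\ D_x\sigma,\ D_xf\ \text{ are $C$-Lipschitz in $a$.}
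\end{gathered}
\end{equation}
Also $|\Sigma^{1/2}-I|\le|\Sigma-I|$. Hence every process $X$ as in Theorem~\ref{thm occupation} satisfies
\begin{equation}\label{coupling}
\E|X_t-W_t|^2\le4K^2t\,,\qquad t\le1\,.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem descent}]
We have $|Y_T|\le K$ and $|D_x\cH|\le C(1+|y|+|z|)$. It\^o's formula for $e^{\beta t}|Y_t|^2$, with $\beta$ large, gives
\begin{equation}\label{bmo}
|Y_t|^2+\E_t\int_t^T|Z_s|^2\,ds\le C\,.
\end{equation}
Put $X'=X^{\alpha'}$, $\xi=X'-X$ and $\xi^*_t=\sup_{s\le t}|\xi_s|^2$.
For a function $\phi$ write $[\phi]_t=\phi(t,X_t,Y_t,Z_t,\alpha'_t)-\phi(t,X_t,Y_t,Z_t,\alpha_t)$.
Taylor's formula for $g$ and It\^o's formula for $Y\cdot\xi$ yield
\[
\begin{split}
J(\alpha')-J(\alpha)\le\E\int_0^T\big(&\cH(t,X'_t,Y_t,Z_t,\alpha'_t)-\cH(t,X_t,Y_t,Z_t,\alpha_t)\\
&-\xi_t\cdot D_x\cH(t,X_t,Y_t,Z_t,\alpha_t)\big)\,dt+\tfrac K2\E|\xi_T|^2\,.
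\end{split}
\]
By~\eqref{coef} and~\eqref{bmo}, the integrand is at most $[\cH]_t+|[D_x\cH]_t|^2+C(1+|Z_t|)\xi^*_t$.
Since $\xi^*$ is adapted, continuous and increasing,~\eqref{bmo} gives
\[
\E\int_0^T|Z_t|\,\xi_t^*\,dt=\E\int_0^T\E_s\Big[\int_s^T|Z_t|\,dt\Big]\,d\xi^*_s\le C\,\E\xi^*_T\,.
\]
Finally, the inequalities of Doob and Gronwall give $\E\xi_T^*\le C\,\E\int_0^T(|[b]_t|^2+|[\sigma]_t|^2)\,dt$.
The lemma follows from~\eqref{augmented}.
\end{proof}

The Hilbert--Schmidt bound enters the proof of Theorem~\ref{thm occupation} through~\eqref{coupling} and the following inequality.

\begin{lemma}\label{lem det}
Let $\Sigma\ge K^{-1}I$ and $|\Sigma-I|\le K$. For every $N\in\mathbb S^d$ with $I+N>0$,
\[
\log\det(I+N)-\Sigma:N\le\min\Big\{K|N|\,,\ 2K(K+1)^2-\frac{|N|}{2K}\Big\}\,.
\]
\end{lemma}
\begin{proof}
The first bound follows from $\log\det(I+N)\le\tr N$.
For the second we may assume $N\ne0$. Put $\Sigma'=\Sigma-N/(2K|N|)$, so that $\Sigma'\ge(2K)^{-1}I$ and $|\Sigma'-I|\le K+1$.
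The matrix $\Sigma'(I+N)$ has positive eigenvalues, so $\log\det(\Sigma'(I+N))\le\tr(\Sigma'(I+N))-d$. Thus
\[
\log\det(I+N)\le\Sigma:N-\frac{|N|}{2K}+\big(\tr\Sigma'-d-\log\det\Sigma'\big)\,.
\]
Since $\lambda-1-\log\lambda\le(\lambda-1)^2/\lambda$ for $\lambda>0$, the bracket is at most $2K|\Sigma'-I|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm occupation}]
In this proof $C$ depends only on $K$.
Brownian scaling multiplies the drift by $\sqrt r\le1$, so we may assume $r=1$.
An indicator can be approximated in $L^1(\mu+\gamma)$ by functions $\varphi\in C_c^\infty((1,2)\times\R^d)$ with $0\le\varphi\le1$.
It is therefore enough to prove both implications with $\int\varphi\,d\mu$ and $\int\varphi\,d\gamma$ in place of $\mu(B)$ and $\gamma(B)$, and then to halve $\delta$.

\emph{Step 1: an extremal equation.}
Let $\psi\in C_c^\infty((1,2)\times\R^d)$. By Theorem~\ref{thm classical} there is $u\in C_b^{1,2}([0,2]\times\R^d)$ with
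\[
\partial_tu+\min_{(b,\Sigma)\in\cK}\big(b\cdot Du+\tfrac12\Sigma:D^2u\big)=\psi\,,\qquad u(2,\cdot)=0\,.
\]
It\^o's formula gives $\E u(t,X_t)\le-\int\psi\,d\mu$ for $t\le1$.

Let $\gamma_d$ be the standard Gaussian measure on $\R^d$. Put $t=e^{2s}$ and $s_*=\frac12\log2$, and for $s\le s_*$ define
\[
w(s,y)=u(t,\sqrt t\,y)\,,\qquad\bar\psi(s,y)=2t\,\psi(t,\sqrt t\,y)\,.
\]
Then $\int\psi\,d\gamma=\int_0^{s_*}\int\bar\psi\,d\gamma_d\,ds$. At each point $(s,y)$ there is $(b,\Sigma)\in\cK$ with
\begin{equation}\label{ou}
\partial_sw-y\cdot Dw+2e^sb\cdot Dw+\Sigma:D^2w=\bar\psi\,,\qquad |2e^sb|\le3K\,.
\end{equation}
Define
\[
v(s,z)=\min_{y\in\R^d}\big(w(s,y)+\tfrac12|y-z|^2\big)\,.
\]
Clearly $v(s_*,\cdot)=0$. Taking $z=W_t/\sqrt t$ and $y=X_t/\sqrt t$, and using~\eqref{coupling}, we get
\begin{equation}\label{start}
\int v(s,\cdot)\,d\gamma_d\le2K^2-\int\psi\,d\mu\,,\qquad s\le0\,.
\end{equation}

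\emph{Step 2: a Gaussian change of variables.}
At a minimiser $y$ in the definition of $v(s,z)$ we have
\[
z=y+Dw\,,\qquad I+D^2w\ge0\,,\qquad v(s,z)=w+\tfrac12|Dw|^2\,.
\]
In particular $|y-z|\le\sup|Dw|$. So $v(\cdot,z)$ is Lipschitz, with a constant that grows at most linearly in $z$.
Wherever $\partial_sv(s,z)$ exists, it equals $\partial_sw(s,y)$ for every minimiser $y$.

For fixed $s$, the $C^1$ map $y\mapsto y+Dw(s,y)$ sends the closed set of all minimisers onto $\R^d$.
On this set its Jacobian relative to $\gamma_d$ is
\[
\cJ[w]=\mathbf 1_{\{I+D^2w\ge0\}}\det(I+D^2w)\exp\big(-y\cdot Dw-\tfrac12|Dw|^2\big)\,.
\]
By the area formula, for almost every $s$ and every Borel function $\chi\ge0$ on $\R^2$,
\begin{equation}\label{area}
\int\chi(v,\partial_sv)\,d\gamma_d\le\int\chi\big(w+\tfrac12|Dw|^2,\partial_sw\big)\,\cJ[w]\,d\gamma_d\,.
\end{equation}
Where $\cJ[w]>0$, equation~\eqref{ou} gives
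\[
\partial_sw+\log\cJ[w]=\bar\psi-2e^sb\cdot Dw-\tfrac12|Dw|^2+\log\det(I+D^2w)-\Sigma:D^2w\,.
\]
Write $Q=|Dw|+|D^2w|$. Lemma~\ref{lem det} now shows that, everywhere,
\begin{equation}\label{jacobian}
e^{\partial_sw}\cJ[w]\le\exp\Big(\bar\psi+\min\Big\{3KQ\,,\ C-\frac Q{2K}\Big\}\Big)\,.
\end{equation}

\emph{Step 3: the first implication.}
Take $\psi=n\varphi$ with $n\ge1$, so that $0\le\bar\psi\le4n$.
By Jensen's inequality,~\eqref{area} and~\eqref{jacobian},
\[
\int\partial_sv\,d\gamma_d\le\log\int e^{\partial_sv}\,d\gamma_d\le C+\log\int e^{\bar\psi}\,d\gamma_d\le C+e^{4n}\int\bar\psi\,d\gamma_d\,.
\]
Integrate over $[0,s_*]$ and use~\eqref{start} at $s=0$. This gives
\[
\int\varphi\,d\mu\le\frac Cn+e^{4n}\int\varphi\,d\gamma\,.
\]
It remains to choose $n$ large and then $\delta$ small.

\emph{Step 4: the second implication.}
Suppose that $\int\varphi\,d\mu\le\delta$ and take $\psi=-\varphi/\delta$. Then $w\ge0$ by the maximum principle. Put
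\[
\Theta=w+|Dw|+|D^2w|+|\bar\psi|\,.
\]
We will show that $\Theta$ is bounded on most of $[0,s_*]\times\R^d$ by a constant independent of $\delta$ and $d$.

Let $\ell\ge1$, and let $\nu=ds\otimes\gamma_d$ on $[-\ell,s_*]\times\R^d$. Its mass is at most $\ell+1$.
For $\lambda\ge1$, Steps 1 and 2 apply to $\psi/\lambda$ and $w/\lambda$. Let $v_\lambda\ge0$ be the corresponding function $v$.
By~\eqref{start} and Markov's inequality, $v_\lambda(-\ell,z)\le\ell$ on a set of $\gamma_d$-measure at least $1-C/\ell$.
For $z$ in this set, the function $s\mapsto s+v_\lambda(s,z)$ is nonpositive at $s=-\ell$ and equals $s_*$ at $s=s_*$.
So it crosses the whole interval $[0,s_*]$, and its derivative is at most $e^{\partial_sv_\lambda}$.
Hence, by~\eqref{area},
\begin{equation}\label{crossing}
s_*\Big(1-\frac C\ell\Big)\le\int\mathbf 1_{[0,s_*]}(s+v_\lambda)\,e^{\partial_sv_\lambda}\,d\nu\le\int I_\lambda\,d\nu\,,
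\end{equation}
where
\[
I_\lambda=\mathbf 1_{[0,s_*]}\Big(s+\frac w\lambda+\frac{|Dw|^2}{2\lambda^2}\Big)\,e^{\partial_sw/\lambda}\,\cJ[w/\lambda]\,.
\]
We have $\bar\psi\le0$, and $w/\lambda\le\ell+1$ wherever $I_\lambda\ne0$. So for any integer $m\ge2$ the two bounds in~\eqref{jacobian} give
\begin{equation}\label{two bounds}
\begin{aligned}
I_\lambda&\le e^{C+\ell}e^{-\Theta/(2K\lambda)}&&\text{everywhere,}\\
I_\lambda&\le e^{3K/m}\,\mathbf 1_{\{s\ge-2/m\}}&&\text{on }\{\Theta\le\lambda/m\}\,.
\end{aligned}
\end{equation}

The sets $\{\lambda/m<\Theta\le\lambda m\}$, for $\lambda=m,m^3,\dots,m^{2m-1}$, are disjoint.
We fix one of these $m$ values of $\lambda$ for which the set has $\nu$-measure at most $(\ell+1)/m$.
Split the last integral in~\eqref{crossing} over this set, the set $\{\Theta\le\lambda/m\}$ and the set $\{\Theta>\lambda m\}$. By~\eqref{two bounds},
\[
s_*\Big(1-\frac C\ell\Big)\le e^{3K/m}\Big(\nu\big(s\ge0,\ \Theta\le m^{2m}\big)+\frac2m\Big)+e^{C+\ell}(\ell+1)\Big(\frac1m+e^{-m/(2K)}\Big)\,.
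\]
Now $\nu(s\ge0)=s_*$. Choosing first $\ell$ and then $m$ large, in terms of $\varepsilon$ and $K$ only, we obtain
\[
\nu\big(s\ge0,\ \Theta>m^{2m}\big)\le\varepsilon/8\,.
\]
Finally, $\delta|\bar\psi|\le\min\{4,\delta\Theta\}$, and so
\[
\int\varphi\,d\gamma=\int_{\{s\ge0\}}\delta|\bar\psi|\,d\nu\le\frac\varepsilon2+\delta m^{2m}\,.
\]
The choice $\delta=\varepsilon m^{-2m}/2$ completes the proof.
\end{proof}

We next turn Theorem~\ref{thm occupation} into a H\"older estimate for vector-valued functions.
Let $\cL$ be as in Theorem~\ref{thm regularity}(i).
Given a starting point $\zeta=(t,x)$, let $X$ be the diffusion with coefficients $(\bar b,\bar\Sigma^{1/2})$ and $X_t=x$.
For a function $N$ of $(t,x)$ we write $N_h=N(t+h,X_{t+h})$, $0\le h\le T-t$.

\begin{lemma}\label{lem oscillation}
Let $N\in C_b^{1,2}([0,T]\times\R^d)$ take values in a Euclidean space of any dimension.
Suppose that $|N|\le S$, that $|DN(T,\cdot)|\le S$, and that for every starting point and every $h\le T-t$,
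\begin{equation}\label{drift}
\E\int_0^h|(\cL N)_s|\,ds\le K\,\E|N_h-\E N_h|+S\sqrt h\,.
\end{equation}
Then, for some $\theta\in(0,1)$ and $C$ depending only on $K$ and $T$,
\[
\big(\E|N_h-N_0|^2\big)^{1/2}\le CSh^{\theta/2}\,,\qquad|N(t,x)-N(t,x')|\le CS|x-x'|^\theta\,.
\]
\end{lemma}
\begin{proof}
We may assume $S=1$. Put
\[
M_h=N_h-N_0-\int_0^h(\cL N)_s\,ds\,,\qquad B_h=\int_0^h|(\cL N)_s|\,ds\,,
\]
and keep both constant after $h=T-t$. The process $M$ is a continuous martingale, so
\[
\omega(h)=\sup_\zeta\E\big[|M_h|+B_h\big]
\]
is nondecreasing. Since $\E|M_h|\le\E|N_h-\E N_h|+2\E B_h$, assumption~\eqref{drift} gives
\begin{equation}\label{dispersion}
\E\big[|M_h|+B_h\big]\le4K\,\E|N_h-\E N_h|+3\sqrt h\,,\qquad h\le T-t\,.
\end{equation}
In particular $\omega\le C$.

We use the John--Nirenberg argument.
By the strong Markov property and Doob's inequality, after any stopping time the conditional probability that $M$ moves a further distance $2\omega(h)$ before time $h$ is at most $\frac12$.
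Hence $\sup_{s\le h}|M_s|$ exceeds $2j\omega(h)$ with probability at most $2^{-j}$. The same holds for $B_h$. Therefore
\begin{equation}\label{jn}
\E\Big[\sup_{s\le h}|M_s|^2+B_h^2+\sup_{s\le h\wedge(T-t)}|N_s-N_0|^2\Big]\le C\omega(h)^2\,.
\end{equation}

We claim that, for some integer $n=n(K,T)\ge2$,
\begin{equation}\label{decay}
\omega(4^{-n}h)\le\tfrac12\omega(h)+C\sqrt h\,,\qquad h\le1\,.
\end{equation}
Fix $\zeta$ and $h$, and write $\omega=\omega(h)$. We may assume $\omega>0$.

Suppose first that $T-t\le h$.
By~\eqref{coupling}, $N(T,X_T)$ is within $C\sqrt h$ of $N(T,x+W_T-W_t)$ in $L^2$.
By the Gaussian Poincar\'e inequality, applied to each component, the latter variable is within $\sqrt h$ of its mean in $L^2$.
So~\eqref{dispersion} at time $T-t$ gives $\E[|M_s|+B_s]\le C\sqrt h$ for all $s$.

Suppose now that $T-t>h$.
Consider the $n$ intervals $[r,4r]$ with $r=4^{-j}h$, $1\le j\le n$.
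By~\eqref{jn} and the orthogonality of martingale increments, one of them satisfies
\[
\omega^{-2}\,\E|M_{4r}-M_r|^2+\omega^{-1}\,\E[B_{4r}-B_r]\le C/n\,.
\]
For this $r$ we have
\begin{equation}\label{quiet}
\E|N_s-N_{s'}|\le C\omega/\sqrt n\,,\qquad s,s'\in[r,4r]\,.
\end{equation}
Let $U$ and $\gamma$ be as in Theorem~\ref{thm occupation}. Let $\mu_\zeta$ be the law of the space-time increment $(U,X_{t+U}-x)$ of the diffusion started at $\zeta$.
For $\varepsilon>0$ define
\[
\begin{split}
E_1&=\{(\xi,\xi'):|N(\zeta+\xi)-N(\zeta+\xi+\xi')|>\varepsilon\omega\}\,,\\
E_2&=\{(\xi,\xi'):|N(\zeta+\xi)-N(\zeta+\xi')|>2\varepsilon\omega\}\,.
\end{split}
\]
By~\eqref{quiet} and the Markov property, $E_1$ has measure at most $C/(\varepsilon\sqrt n)$ under $\mu_\zeta(d\xi)\mu_{\zeta+\xi}(d\xi')$.

Theorem~\ref{thm occupation} extends to such two-step laws.
Indeed, let $\delta$ correspond to $\varepsilon'$ in that theorem, and let a set have two-step measure at most $\delta^2$.
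Its section at $\xi$ has $\mu_{\zeta+\xi}$-measure at most $\delta$, except for $\xi$ in a set of $\mu_\zeta$-measure at most $\delta$.
So its $\gamma\otimes\gamma$-measure is at most $2\varepsilon'$.
The same reasoning passes from $\gamma\otimes\gamma$ to $\mu_\zeta\otimes\mu_\zeta$.

It follows that $(\gamma\otimes\gamma)(E_1)$ is as small as we wish when $n$ is large.
If $(\xi,\xi')\in E_2$, then $(\xi,\xi')\in E_1$ or $(\xi',\xi)\in E_1$.
The measure $\gamma\otimes\gamma$ is symmetric, so $(\gamma\otimes\gamma)(E_2)\le2(\gamma\otimes\gamma)(E_1)$.
Hence we can choose $n=n(\varepsilon,K,T)$ so that $(\mu_\zeta\otimes\mu_\zeta)(E_2)\le\varepsilon^2$.
By Jensen's inequality, the Cauchy--Schwarz inequality and~\eqref{jn},
\[
\E|N_U-\E N_U|\le\iint|N(\zeta+\xi)-N(\zeta+\xi')|\,\mu_\zeta(d\xi)\mu_\zeta(d\xi')\le C\varepsilon\omega\,.
\]
Thus some $s\in[r,2r]$ satisfies $\E|N_s-\E N_s|\le2\,\E|N_s-\E N_U|\le C\varepsilon\omega$.
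By~\eqref{dispersion}, $\E[|M_s|+B_s]\le C\varepsilon\omega+3\sqrt h$.
We fix $\varepsilon$ with $C\varepsilon\le\frac12$. Since $s\ge4^{-n}h$, this proves~\eqref{decay}.

Iterating~\eqref{decay} gives $\omega(4^{-nj})\le C2^{-j}$, that is, $\omega(h)\le Ch^{\theta/2}$ with $\theta=1/n$.
Together with~\eqref{jn} this is the first assertion.

For the second, put $r=|x-x'|^2$. We may assume $0<r\le\frac12$.
If $T-t<2r$, drive the diffusions $X$ and $X'$ from $(t,x)$ and $(t,x')$ by the same Wiener process. The first assertion and~\eqref{coupling} give
\[
|N(t,x)-N(t,x')|\le Cr^{\theta/2}+\E|X_T-X'_T|\le Cr^{\theta/2}\,.
\]
Otherwise, let $\pi$ and $\pi'$ be the laws of $(t+U,X_{t+U})$ and $(t+U,X'_{t+U})$, with $U$ uniform on $[r,2r]$.
The translate of $\gamma$ by $x'-x$ has a density with respect to $\gamma$ whose second moment is at most $e$.
By this fact and Theorem~\ref{thm occupation}, there is $\delta=\delta(K)>0$ such that $\pi(E)\le\delta$ implies $\pi'(E)\le\frac14$.
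By the first assertion and Chebyshev's inequality, for large $C$ both sets
\[
\{|N-N(t,x)|>Cr^{\theta/2}\}\qquad\text{and}\qquad\{|N-N(t,x')|>Cr^{\theta/2}\}
\]
therefore have $\pi'$-measure at most $\frac14$. Some point lies in neither, and the assertion follows.
\end{proof}

We apply this lemma to a smooth approximation of the Bellman equation. Let
\[
\Phi(q)=\min_{a\in A}\big(a\cdot q+f_2(a)\big)\,,\qquad q\in\R^k\,.
\]
For $\eta\in(0,1]$ let $\Phi_\eta$ be the convolution of $\Phi$ with a smooth probability density supported in the ball of radius $\eta$.
Then $\Phi_\eta$ is concave, $D\Phi_\eta\in A$ and $|\Phi_\eta-\Phi|\le K\eta$. By convex duality,
\[
\Phi_\eta(q)=\min_{a\in A}\big(a\cdot q+f_{2,\eta}(a)\big)\,,\qquad|f_{2,\eta}-f_2|\le K\eta\,,
\]
and the minimum is attained at $D\Phi_\eta(q)$.
Under Assumption~\ref{ass convex}, $D\Phi$ is $\tau^{-1}$-Lipschitz. In that case $\|D^2\Phi_\eta\|\le1/\tau$ and $|D\Phi_\eta-D\Phi|\le\eta/\tau$.

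By Theorem~\ref{thm classical} there is $V^\eta\in C_b^\infty([0,T]\times\R^d)$ with $V^\eta(T,\cdot)=g$ and
\begin{equation}\label{bellman}
\partial_tV^\eta+\tfrac12\Delta V^\eta+\Phi_\eta(q)=0\,,\qquad q=c^\top\mathsf j\,,\quad\mathsf j=(1,DV^\eta,D^2V^\eta)\,.
\end{equation}
For every $a\in A$ this gives
\begin{equation}\label{advantage}
\partial_tV^\eta+b(a)\cdot DV^\eta+\tfrac12\Sigma(a):D^2V^\eta+f(a)=a\cdot q+f_2(a)-\Phi_\eta(q)\,.
\end{equation}
The right-hand side is at least $-K\eta$ for all $a$. It is at most $K\eta$ for the smooth feedback $\bar a=D\Phi_\eta(q)$.
So It\^o's formula yields
\begin{equation}\label{approx}
|V^\eta-V|\le KT\eta\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm regularity}]
Part (i) is Lemma~\ref{lem oscillation} for $N=(1-t/T)u$ and $S=C(\sup|u|+\sup|\cL u|)$.

For part (ii), by~\eqref{approx} and the Arzel\`a--Ascoli theorem it suffices to prove the bounds for $V^\eta$, uniformly in $\eta$.
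Let $\cL$ have the coefficients $(\bar b,\bar\Sigma)=(b,\Sigma)(t,x,\bar a(t,x))$. Expectations below refer to the corresponding diffusion, from an arbitrary starting point $(t,x)$. Put
\[
p=DV^\eta\,,\qquad N=D^2V^\eta\,,\qquad R=\partial_tV^\eta+\tfrac12\Delta V^\eta=-\Phi_\eta(q)\,,\qquad S=1+\sup|N|\,.
\]
Define $\Gamma_{ij}=-\partial_iq\cdot D^2\Phi_\eta(q)\,\partial_jq$. By concavity the matrix $\Gamma$ is nonnegative definite, so $|\Gamma|\le\tr\Gamma$.

Apply $D$, $D^2$ and $\partial_t+\frac12\Delta$ to~\eqref{bellman}. In each case the terms in which all derivatives fall on $\mathsf j$ combine with the heat operator to give $\cL$. We obtain
\begin{equation}\label{differentiated}
\cL p_i=-(\partial_ic\,\bar a)\cdot\mathsf j\,,\qquad\cL N=\Gamma+e\,,\qquad\cL R=\tfrac12\tr\Gamma+e_0\,,
\end{equation}
where
\[
\begin{split}
e_{ij}&=-(\partial_ic\,\bar a)\cdot\partial_j\mathsf j-(\partial_jc\,\bar a)\cdot\partial_i\mathsf j-(\partial_{ij}c\,\bar a)\cdot\mathsf j\,,\\
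e_0&=-\textstyle\sum_i(\partial_ic\,\bar a)\cdot\partial_i\mathsf j-\big((\partial_tc+\tfrac12\Delta c)\bar a\big)\cdot\mathsf j\,.
\end{split}
\]

\emph{Step 1: energy estimates.}
By~\eqref{data bounds}, $|\cL p|\le C(1+|p|+|N|)$. Hence $\cL|p|^2\ge(2K)^{-1}|N|^2-C(1+|p|^2)$, and It\^o's formula gives
\begin{equation}\label{energy1}
|p(t,x)|^2+\E\int_0^{T-t}|N_s|^2\,ds\le C\,.
\end{equation}
Consequently $|q|\le CS$, the oscillation of $R$ is at most $CS$, and $|e|+|e_0|\le C(S+|DN|)$.

Let $\mathcal E=\E\int_0^{T-t}|(DN)_s|^2\,ds$.
The equation for $R$ gives $\E\int_0^{T-t}\tr\Gamma_s\,ds\le C(S+\sqrt{\mathcal E})$.
The equation for $N$ gives $\cL|N|^2\ge K^{-1}|DN|^2-2S(\tr\Gamma+|e|)$.
Together they yield $\mathcal E\le CS^2+CS\sqrt{\mathcal E}$, so $\mathcal E\le CS^2$. Therefore
\begin{equation}\label{errors}
\E\int_0^h(|e|+|e_0|)_s\,ds\le CS\sqrt h\,.
\end{equation}

\emph{Step 2: $N$ satisfies~\eqref{drift}.}
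Freeze the coefficients at the starting point by setting
\[
F(N')=\Phi_\eta\big(c(t,x)^\top(1,p(t,x),N')\big)\,,\qquad N'\in\mathbb S^d\,.
\]
This function is $C$-Lipschitz, and $R_0=-F(N_0)$.
It\^o's formula and~\eqref{data bounds} give $\E|c_h-c_0|\le C\sqrt h$ and $\E|p_h-p_0|\le CS\sqrt h$. Hence
\[
\E|R_h+F(N_h)|\le CS\sqrt h\,.
\]
Let $P=\E\int_0^h\Gamma_s\,ds\ge0$. By~\eqref{differentiated} and~\eqref{errors},
\[
|\E N_h-N_0-P|+|\E R_h-R_0-\tfrac12\tr P|\le CS\sqrt h\,.
\]
Since $D\Phi_\eta\in A$, the mean value theorem gives $a\in A$ with
\[
\tfrac12\tr P+F(N_0+P)-F(N_0)=\tfrac12\Sigma(t,x,a):P\ge\frac{\tr P}{2K}\,.
\]
Combining the last three displays, we find
\[
\frac{\tr P}{2K}\le F(\E N_h)-\E F(N_h)+CS\sqrt h\le C\,\E|N_h-\E N_h|+CS\sqrt h\,.
\]
Also $\E\int_0^h|(\cL N)_s|\,ds\le\tr P+CS\sqrt h$. So~\eqref{drift} holds with $C$ and $CS$ in place of $K$ and $S$.

\emph{Step 3: the bound on $N$.}
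We have $|DN(T,\cdot)|=|D^3g|\le K$, so Lemma~\ref{lem oscillation} applies and gives
\begin{equation}\label{holder}
\big(\E|N_h-N_0|^2\big)^{1/2}\le CSh^{\theta/2}\,,\qquad|N(t,x)-N(t,x')|\le CS|x-x'|^\theta\,.
\end{equation}
If $h\le T-t$, then~\eqref{energy1} and~\eqref{holder} give $|N(t,x)|\le Ch^{-1/2}+CSh^{\theta/2}$.
If $h>T-t$, comparison with $D^2g(X_T)$ gives $|N(t,x)|\le K+CSh^{\theta/2}$.
Fix $h$ with $Ch^{\theta/2}\le\frac12$ and take the supremum over $(t,x)$. As $S$ is finite, we get $S\le C$.
With~\eqref{energy1} and~\eqref{holder}, this proves the first part of (ii).

\emph{Step 4: the third derivative.}
Let Assumption~\ref{ass convex} hold, and allow $C$ to depend on $\tau$.
We have $|Dq|\le C(1+|DN|)$, $|D\bar a|\le|Dq|/\tau$ and $|\Gamma|\le|Dq|^2/\tau$.
Put $\Lambda=C_1(1+\sup|DN|)$. If $C_1=C_1(K,T,\tau)\ge1$ is large enough, then $\bar b$ and $\bar\Sigma^{1/2}$ are $\Lambda$-Lipschitz in $x$, and $|\cL N|\le\Lambda^2$.

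Let $\varepsilon\in(0,1)$, $h=\varepsilon^2\Lambda^{-2}$ and $h'=\min\{h,T-t\}$. We differentiate
\[
N(t,x)=\E N_{h'}-\int_0^{h'}\E(\cL N)_s\,ds
\]
in $x$, using Lemma~\ref{lem gradient}.
The derivative of the first term is at most $Ch^{(\theta-1)/2}$ if $h'=h$, by~\eqref{holder}. It is at most $C$ if $h'=T-t$.
The derivative of the integral is at most $C\Lambda^2\sqrt h$. Hence
\[
\Lambda\le C+C(\Lambda/\varepsilon)^{1-\theta}+C\varepsilon\Lambda\,.
\]
Choosing $\varepsilon$ with $C\varepsilon\le\frac12$ gives $\Lambda\le C$. Thus
\begin{equation}\label{third}
|DV^\eta|+|D^2V^\eta|+|D^3V^\eta|+|q|+|Dq|\le C(K,T,\tau)\,,
\end{equation}
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
In this proof $C$ depends on $K$, $T$ and $\tau$.
Fix $\alpha\in\mathcal A$ with its state and adjoint processes $(X,Y,Z)$. All functions are evaluated along these processes. Let
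\[
\cD_t=\cH(\alpha_t)-\min_{a\in A}\tilde\cH(\alpha_t,a)\ge0\,.
\]
If $\alpha^+$ is obtained from $\alpha$ by one step of the algorithm, Lemma~\ref{lem descent} gives
\begin{equation}\label{decrease}
J(\alpha)-J(\alpha^+)\ge\E\int_0^T\cD_t\,dt\,.
\end{equation}
We will prove that
\begin{equation}\label{pl}
J(\alpha)-J^*\le C\rho\,\E\int_0^T\cD_t\,dt\,.
\end{equation}

Fix $\eta$ and let $q$ be as in~\eqref{bellman}. Put
\[
\hat a=D\Phi(q)\,,\qquad G_t=\alpha_t\cdot q+f_2(\alpha_t)-\Phi(q)\,.
\]
The point $\hat a$ is the minimiser in the definition of $\Phi(q)$. By strong convexity and~\eqref{third},
\begin{equation}\label{G bounds}
\tfrac\tau2|\alpha_t-\hat a|^2\le G_t\le C\,.
\end{equation}
It\^o's formula,~\eqref{advantage} and~\eqref{approx} give
\begin{equation}\label{gap}
\Big|J(\alpha)-J^*-\E\int_0^TG_t\,dt\Big|\le2KT\eta\,.
\end{equation}

\emph{Step 1: the error in the adjoint processes.}
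Let $\hat Y=Y-DV^\eta$ and $\hat Z=Z-D^2V^\eta\sigma(\alpha)$. Differentiating~\eqref{advantage} in $x$ with $a$ fixed, we get
\[
\big(\partial_t+b(a)\cdot D+\tfrac12\Sigma(a):D^2\big)DV^\eta+D_x\cH\big(t,x,DV^\eta,D^2V^\eta\sigma(a),a\big)=(Dq)^\top(a-\bar a)\,.
\]
Since $D_x\cH$ is affine in $(y,z)$, it follows that
\[
d\hat Y_t=-\Xi_t\,dt+\hat Z_t\,dW_t\,,\qquad\hat Y_T=0\,,\qquad|\Xi_t|\le C\big(|\hat Y_t|+|\hat Z_t|+\sqrt{G_t}+\eta\big)\,.
\]
Here we used~\eqref{coef},~\eqref{third},~\eqref{G bounds} and $|\bar a-\hat a|\le\eta/\tau$. For $\beta>0$, Young's inequality gives
\[
2\hat Y\cdot\Xi\le\Big(C+\frac\beta2\Big)|\hat Y|^2+\frac12|\hat Z|^2+\frac C\beta(G+\eta^2)\,.
\]
Apply It\^o's formula to $e^{\beta t}|\hat Y_t|^2$. For all sufficiently large $\beta$, with $C$ independent of $\beta$, we obtain
\begin{equation}\label{weighted}
\E\int_0^Te^{\beta t}\big(|\hat Y_t|^2+|\hat Z_t|^2\big)\,dt\le\frac C\beta\,\E\int_0^Te^{\beta t}(G_t+\eta^2)\,dt\,.
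\end{equation}

\emph{Step 2: a pointwise inequality.} We claim that
\begin{equation}\label{pointwise}
G_t\le C\rho\,\cD_t+C\big(|\hat Y_t|^2+|\hat Z_t|^2\big)\,.
\end{equation}
If $|\hat Z_t|>1$, this follows from~\eqref{G bounds}.
Otherwise $|Y_t|+|Z_t|\le C$, by~\eqref{bmo} and~\eqref{third}.
For $\lambda\in(0,1]$ let $a=\alpha_t+\lambda(\hat a-\alpha_t)\in A$, and write $[\phi]=\phi(a)-\phi(\alpha_t)$.
Since $[\Sigma]=[\sigma]\sigma(\alpha_t)+\sigma(\alpha_t)[\sigma]+[\sigma]^2$, we have
\[
[\cH]=(a-\alpha_t)\cdot q+[f_2]-\tfrac12[\sigma]^2:D^2V^\eta+[b]\cdot\hat Y_t+[\sigma]:\hat Z_t\,.
\]
By convexity of $f_2$, the first two terms sum to at most $-\lambda G_t$.
By~\eqref{coef} and~\eqref{G bounds}, each of $|[b]|$, $|[\sigma]|$ and $|[D_x\cH]|$ is at most $C\lambda\sqrt{G_t}$. As $\rho\ge1$, it follows that
\[
-\cD_t\le\tilde\cH(\alpha_t,a)-\cH(\alpha_t)\le-\lambda G_t+C\rho\lambda^2G_t+\tfrac14\lambda G_t+C\lambda\big(|\hat Y_t|^2+|\hat Z_t|^2\big)\,.
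\]
The choice $\lambda=1/(4C\rho)$ gives~\eqref{pointwise}.

\emph{Step 3: convergence of the costs.}
Multiply~\eqref{pointwise} by $e^{\beta t}$, integrate, and insert~\eqref{weighted}.
For a large $\beta=\beta(K,T,\tau)$ the term containing $G$ on the right can be absorbed on the left. This leaves
\[
\E\int_0^TG_t\,dt\le C\rho\,\E\int_0^T\cD_t\,dt+C\eta^2\,.
\]
We use~\eqref{gap} and let $\eta\to0$ to obtain~\eqref{pl}. By~\eqref{decrease} and~\eqref{pl},
\[
J(\alpha^n)-J^*\le\Big(1-\frac1{C\rho}\Big)\big(J(\alpha^{n-1})-J^*\big)\,.
\]
Moreover $J(\alpha^0)-J^*\le C$, by~\eqref{G bounds} and~\eqref{gap}.
Inequalities~\eqref{decrease} and~\eqref{pl} also show that $\alpha$ is optimal if and only if $\cD=0$ almost everywhere. This is the last assertion of the theorem.

\emph{Step 4: convergence of the controls.}
By~\eqref{third}, the feedback $\hat a(t,x)$ is $C$-Lipschitz in $x$.
By~\eqref{coef} and~\eqref{G bounds}, the coefficients of $X^\alpha$ differ from $(b,\sigma)(t,X^\alpha_t,\hat a(t,X_t^\alpha))$ by at most $C\sqrt{G_t}$.
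Let $\alpha'$ be a second control, with corresponding process $G'$. Gronwall's inequality gives
\[
\sup_{t\le T}\E|X^\alpha_t-X_t^{\alpha'}|^2\le C\,\E\int_0^T(G_t+G'_t)\,dt\,.
\]
Also $|\alpha_t-\alpha'_t|^2\le C(G_t+G_t'+|X_t^\alpha-X_t^{\alpha'}|^2)$. Using~\eqref{gap} and letting $\eta\to0$, we get
\begin{equation}\label{growth}
\E\int_0^T|\alpha_t-\alpha'_t|^2\,dt\le C\big(J(\alpha)+J(\alpha')-2J^*\big)\,.
\end{equation}
Hence $(\alpha^n)$ is a Cauchy sequence in $L^2$. Its limit $\alpha^*$ is admissible, and it is optimal because $J$ is continuous on $\mathcal A$.
Taking $\alpha'=\alpha^*$ in~\eqref{growth} gives uniqueness and the stated rate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The modified problem satisfies Assumption~\ref{ass convex}, and it satisfies Assumption~\ref{ass data} with $K+K^2$ in place of $K$.
Its cost $J_\tau$ obeys $J\le J_\tau\le J+\varepsilon/2$.
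Theorem~\ref{thm main} provides $\rho$ and $n$, depending only on $K$, $T$ and $\varepsilon$, with $J_\tau(\alpha^n)\le\inf J_\tau+\varepsilon/2$.
Then $J(\alpha^n)\le J^*+\varepsilon$.
\end{proof}

\appendix
\section{Auxiliary results}\label{sec appendix}
We use the following classical theorem only for existence and qualitative smoothness. None of its constants, which depend on $d$, enters our estimates.

\begin{theorem}[{\cite[Section 6.4]{krylov}}]\label{thm classical}
Let $(b_i,\Sigma_i,f_i)$ be a family of functions on $[0,T]\times\R^d$ which are bounded, together with their derivatives of each order, uniformly in $i$.
Suppose that $\Sigma_i\ge K^{-1}I$ and $g\in C_b^\infty$. Then the problem
\[
\partial_tu+\inf_i\big(b_i\cdot Du+\tfrac12\Sigma_i:D^2u+f_i\big)=0\,,\qquad u(T,\cdot)=g\,,
\]
has a solution for which $u$, $\partial_tu$, $Du$ and $D^2u$ are bounded and uniformly H\"older continuous.
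\end{theorem}

When the nonlinearity is smooth, as in~\eqref{bellman}, Schauder estimates for difference quotients then give $u\in C_b^\infty$.

The next lemma follows from the Bismut--Elworthy--Li formula~\cite{el}. We include the proof to show that its constant does not depend on any dimension.

\begin{lemma}\label{lem gradient}
Let $X$ solve $dX_s=\bar b(s,X_s)\,ds+\bar\sigma(s,X_s)\,dW_s$ with $X_t=x$.
Suppose that $\bar b,\bar\sigma\in C_b^\infty$ are $\Lambda$-Lipschitz in $x$ for the norm $|\cdot|$, where $\Lambda\ge1$, and that $\bar\sigma$ is a square matrix with $\bar\sigma\bar\sigma^\top\ge K^{-1}I$.
Then for $0<h\le\Lambda^{-2}$ and $\phi\in C_b^\infty(\R^d;\R^m)$,
\[
|D_x\E\phi(X_{t+h})|^2\le e^3\min\Big\{\E|D\phi(X_{t+h})|^2\,,\ \frac Kh\,\E|\phi(X_{t+h})-\E\phi(X_{t+h})|^2\Big\}\,.
\]
\end{lemma}
\begin{proof}
Each of the two bounds can be summed over the components of $\phi$, so we may take $m=1$.
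Let $\xi$ be the derivative of $X$ with respect to $x$ in a unit direction.
It\^o's formula gives $\E|\xi_s|^2\le e^{(2\Lambda+\Lambda^2)h}\le e^3$ for $s\in[t,t+h]$.
The derivative of $\E\phi(X_{t+h})$ in that direction equals
\[
\E\big[D\phi(X_{t+h})\cdot\xi_{t+h}\big]=\E\Big[\big(\phi(X_{t+h})-\E\phi(X_{t+h})\big)\,\frac1h\int_t^{t+h}\bar\sigma^{-1}(s,X_s)\xi_s\cdot dW_s\Big]\,,
\]
where the equality is the Bismut--Elworthy--Li formula. The Cauchy--Schwarz inequality, applied to each side, gives the two bounds.
\end{proof}

\end{document}
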